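\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\gift}{\mathfrak{G}}
\newcommand{\nr}{\mathrm{nr}}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Lie}{Lie}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{const}[thm]{Construction}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{fact}[thm]{}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newenvironment{pf}{\noindent{\sl Proof:}}{\hfill$\square$\medskip}
\numberwithin{equation}{section}
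\makeatletter\let\c@equation\c@thm\makeatother

\begin{document}

\title{Exceptional groups over real surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be the function field of a real algebraic surface. We prove that a torsor under a simply connected $F$-group of type $E_6$, $E_7$, or $E_8$ is trivial if it is trivial over every real closure of $F$. Nothing is assumed about the Tits algebras or the Tits index of the group. This settles the Hasse principle conjecture of Colliot-Th\'el\`ene and Scheiderer for such fields, except for certain trialitarian groups of type $D_4$.

We deduce that the adjoint groups of type $E_7$ over $F$ are classified by the symplectic involution of their gift and the signatures of their Killing form. The involution cannot be replaced by its underlying algebra.
\end{abstract}

\maketitle

Over a number field, the torsors under a semisimple simply connected group $G$ are determined by their behavior at the real places. Colliot-Th\'el\`ene and Scheiderer conjectured that the reason for this is cohomological: the map
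\[
H^1(F,G)\longrightarrow \prod_P H^1(F_P,G)
\]
should be injective for every perfect field $F$ of virtual cohomological dimension at most 2, where $F_P$ runs over the real closures of $F$. This is Hasse Principle Conjecture II of \cite{BP}. For a field without orderings it is Serre's Conjecture II. The analogous statement in dimension 1 was proved by Scheiderer \cite{Sch}, following \cite{CT}. In dimension 2, Bayer-Fluckiger and Parimala \cite{BP} treated the classical groups and the types $G_2$ and $F_4$, and Chernousov \cite{Ch} treated the quasi-split groups of types $D_4$, $E_6$, and $E_7$.

The basic geometric examples of such fields are the function fields of surfaces. For complex surfaces the conjecture is a theorem, by the work of Colliot-Th\'el\`ene, Gille, and Parimala \cite{CGP}, de Jong \cite{dJ}, and de Jong, He, and Starr \cite{dJHS}. Real surfaces present two further difficulties. A group which is not quasi-split may be compact at some orderings and isotropic at others. Moreover, the orderings are not independent: for instance, no element of $\R(x,y)$ is negative on exactly one quadrant. So one cannot choose a maximal torus or a splitting field one ordering at a time, as one does over a number field.

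Our main result, Theorem \ref{main}, is that {\em the conjecture holds over function fields of real surfaces for all groups of types $E_6$, $E_7$, and $E_8$}, and hence for all groups without trialitarian factors. It also covers the trialitarian groups which become quasi-split over $F(\sqrt{-1})$. We do not settle the remaining trialitarian groups (see \ref{rest}), nor the conjecture over general fields.

The proof uses the topology of the real locus in place of independence of orderings. In Section \ref{locsec} we show that a torsor which is trivial at all orderings is trivial along each curve and near each real point of a suitable model. In Section \ref{appsec} we make these trivializations agree. In Section \ref{constsec} we join them into a smooth section with finitely many meromorphic singularities, and approximate its image in a flag variety by a rational section. This reduces the torsor to a proper subgroup {\em without losing triviality at the orderings}, which is the main point. In Section \ref{mainsec} we pass from there to a classical group.

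Several ideas are borrowed. The division of a surface into points, curves, and branches comes from field patching \cite{HHK}, and the use of tori to prove weak approximation goes back to Kneser and Harder \cite{Ha}. The approximation of smooth sections with prescribed jets is modeled on the tight approximation of Benoist and Wittenberg \cite{BW}. (For recent progress on that subject over real curves see \cite{Wu}, which we do not use.)

Garibaldi \cite{G} described the adjoint groups of type $E_7$ as the automorphism groups of gifts $(A,\sigma,\pi)$, pointed out that the symplectic involution $\sigma$ is an invariant of the group, and computed it over real-closed fields. In Section \ref{giftsec} we show that over a real surface this involution and the signatures of the Killing form make up a complete set of invariants.

\subsection*{Notations and conventions}
All fields have characteristic 0. We write $\vcd L$ for the cohomological dimension of $L(\sqrt{-1})$, and $L_P$ for the real closure of $L$ at an ordering $P$. A torsor over $L$ is {\em locally trivial} if it has a point over every $L_P$. This property is preserved by field extensions.

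Throughout, $F$ is a finitely generated extension of $\R$ of transcendence degree 2, and $K:=F(\sqrt{-1})$. A {\em model} of $F$ is a smooth projective $\R$-surface with function field $F$. {\em Simple} means absolutely almost simple. Simple roots are numbered as in Bourbaki. We write $G(L)^+$ for the subgroup generated by the $L$-points of the unipotent radicals of the parabolic $L$-subgroups of $G$. For semialgebraic geometry we refer to \cite{BCR}.

\section{Background on Hasse principles} \label{backsec}

\begin{fact} \label{sch}
(Scheiderer \cite{Sch}) Suppose that $\vcd\kappa\le1$. A homogeneous space under a connected linear $\kappa$-group has a $\kappa$-point if it has a point over every real closure of $\kappa$.
\end{fact}

\begin{fact} \label{bp}
(Bayer-Fluckiger and Parimala \cite{BP}) Suppose that $\vcd L\le2$. Let $H$ be a semisimple simply connected $L$-group whose factors are classical (so not trialitarian) or of type $G_2$ or $F_4$. Then every locally trivial $H$-torsor is trivial.
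\end{fact}

\begin{fact} \label{cplx}
The field $K$ is the function field of a complex surface. Hence $H^1(K,G)=1$ for every semisimple simply connected $K$-group $G$ \cite{CGP, dJ, dJHS}. Moreover, a projective homogeneous variety over $K$ has a rational point if its elementary obstruction vanishes \cite[Thm.~3.8]{BCS}. For the variety of maximal parabolic subgroups attached to a simple root $\alpha$, this obstruction is the class of the Tits algebra of the fundamental weight $\omega_\alpha$. So there is a rational point whenever $\omega_\alpha$ lies in the root lattice.
\end{fact}

\begin{fact} \label{bt}
(Bruhat and Tits \cite{BT}) Let $L$ be a henselian discretely valued field with valuation ring $O$ and residue field $\kappa$. Let $L^{\nr}$ be its maximal unramified extension and $\Gamma:=\Gal(L^{\nr}/L)$. For $G$ simple and simply connected over $L$, the groups $G(L^{\nr})$ and $\Gamma$ act on the building of $G$ over $L^{\nr}$. The {\em type} of a facet is the set of types of its vertices.
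\begin{enumerate}
\item[(a)] The orbits of $G(L^{\nr})$ on facets are the sets of facets of a given type. There are $\Gamma$-stable facets, and the maximal ones are conjugate under $G(L)^+$. Hence so are any two $\Gamma$-stable facets of the same type.
\item[(b)] The stabilizer of a $\Gamma$-stable facet $c$ is $\cG_c(O^{\nr})$, for a smooth affine $O$-group $\cG_c$ with connected fibers. Let $H_c$ be the reductive quotient of the special fiber. The facets having $c$ as a face correspond to the parabolic subgroups of $H_c$, and $H^1(\Gamma,\cG_c(O^{\nr}))\to H^1(\kappa,H_c)$ is injective.
\item[(c)] The group $G(L)$ is generated by the subgroups $\cG_c(O)$.
\end{enumerate}
If $\cG$ is a reductive model of $G$, then $\cG(O)$ is the stabilizer in $G(L)$ of a $\Gamma$-stable vertex, so (a) gives $G(L)=\cG(O)\,G(L)^+$.
\end{fact}

\section{Local triviality} \label{locsec}

\begin{lem} \label{dvf}
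Suppose that $\vcd\kappa\le1$, and let $G$ be simple and simply connected over $L:=\kappa((y))$. Then every locally trivial $G$-torsor is trivial.
\end{lem}

\begin{pf}
Since $L^{\nr}$ has cohomological dimension 1, the torsor is given by a cocycle $z\in Z^1(\Gamma,G(L^{\nr}))$. We have two actions of $\Gamma$ on the building, the usual one and its twist by $z$, and they induce the same action on types. Let $c$ and $c'$ be maximal stable facets for these two actions, of types $J$ and $J'$.

For an ordering $P$ of $\kappa$, let $\Gamma_P\subseteq\Gamma$ be the Galois group of $\kappa_P$. Its fixed field $L'$ in $L^{\nr}$ has $\vcd L'\le1$, so $z|_{\Gamma_P}$ is a coboundary by \ref{sch}. The two actions of $\Gamma_P$ are therefore conjugate under $G(L^{\nr})$. By \ref{bt}(a), their maximal stable facets all have the same type, which contains $J\cup J'$. Thus $c$ is a face of a $\Gamma_P$-stable facet of type $J\cup J'$.

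The facets of type $J\cup J'$ which have $c$ as a face are the geometric points of a projective homogeneous $H_c$-variety. We have just seen that this variety has a point over each $\kappa_P$, so it has a $\kappa$-point by \ref{sch}. As $c$ is maximal, $J'\subseteq J$. By symmetry, $J=J'$.

Replacing $z$ by a cohomologous cocycle, we may now assume that $c'=c$, so that $z$ has values in $\cG_c(O^{\nr})$. For $P$ and $L'$ as above, write $z_\gamma=g^{-1}\gamma(g)$ for $\gamma\in\Gamma_P$. Then $gc$ is $\Gamma_P$-stable, so $gc=hc$ for some $h\in G(L')$. Replacing $g$ by $h^{-1}g$, we see that $z|_{\Gamma_P}$ is a coboundary in $\cG_c(O^{\nr})$. So the image of $z$ in $H^1(\kappa,H_c)$ is locally trivial. It is trivial by \ref{sch}, and then $z$ is trivial by \ref{bt}(b).
\end{pf}

For the rest of this section, $G$ is simple and simply connected over $F$, and $E$ is a locally trivial $G$-torsor.

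\begin{lem} \label{val}
Let $O\supseteq\R$ be a valuation ring of $F$ with residue field $\R$. Then $E$ has a point over the henselization $F^h$.
\end{lem}

\begin{pf}
If the value group has rational rank at most 1, then $\vcd F^h\le1$ and \ref{sch} applies. Otherwise the value group is isomorphic to $\Z^2$ as an abstract group, by Abhyankar's theorem. Choose $x,y\in F$ whose values form a basis, and set $R_2:=\R[x^{\pm1},y^{\pm1}]$ and $L:=\R((x))((y))$. The algebraic closures of $F^h$ and of $L$ are both obtained by adjoining $\C$ and all roots of $x$ and $y$. So both absolute Galois groups are identified with $\Pi:=\pi_1(R_2)$.

Let $G_0$ be the split form of $G$ over $\R$. The torsors under $B:=G_0\rtimes\Aut(G_0)$ classify the pairs consisting of a form of $G_0$ and a torsor under that form. Every $B$-torsor over a field containing $\R$ reduces to a finite $\R$-subgroup of $B$ \cite{CGR}. Hence the pair $(G,E)$ over $F^h$ is given by a cocycle $z\in Z^1(\Pi,B(\C))$. Let $z'$ be the projection of $z$ to $\Aut(G_0)(\C)\subseteq B(\C)$. Over any field containing $R_2$, the torsor in the pair defined by $z$ is trivial if and only if $z$ and $z'$ define isomorphic $B$-torsors.

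Consider a subgroup of order 2 of $\Pi$. The restrictions of $z$ and $z'$ to it define $B$-torsors over $\R$ which become isomorphic over a real closure of $F^h$. By Tarski's principle they are isomorphic over $\R$. Therefore the torsor in the pair defined by $z$ over $L$ is locally trivial, and by Lemma \ref{dvf} it is trivial.

The acyclicity theorem of Gille and Pianzola \cite[Thm.~8.1]{GP} says that two $B$-torsors over $R_2$ which are given by cocycles in $Z^1(\Pi,B(\C))$ are isomorphic if they are isomorphic over $L$. So $z$ and $z'$ define isomorphic torsors over $R_2$, and hence over $F^h$.
\end{pf}

\begin{prop} \label{model}
There is a model $S$ of $F$ such that $E$ has a point over $\Frac\cO^h_{S,p}$ for every $p\in S(\R)$.
\end{prop}

\begin{pf}
For a model $S$, let $Y_S\subseteq S(\R)$ be the set of points where the conclusion fails. If $p\notin Y_S$, then $E$ has a point over the function field of an integral \'etale $S$-scheme $S'$ which has a real point above $p$. The image of $S'(\R)$ is open and does not meet $Y_S$. So $Y_S$ is compact.

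The sets $Y_S$ form a filtered inverse system. If none of them is empty, there is a compatible family of points $p_S\in Y_S$. The union of the rings $\cO_{S,p_S}$ is a valuation ring of $F$ with residue field $\R$, and the corresponding field $F^h$ is the union of the fields $\Frac\cO^h_{S,p_S}$. This contradicts Lemma \ref{val}.
\end{pf}

\section{Approximation at a point} \label{appsec}

In this section $\cO:=\R\{x,y\}$ is the ring of convergent power series and $k$ is its fraction field. The ring $\cO$ is factorial. For a prime element $\ell$, we write $k_\ell$ for the completion of $k$, $O_\ell$ for its valuation ring, and $\kappa(\ell)$ for the residue field. The normalization of $\cO/\ell$ is $\R\{t\}$ or $\C\{t\}$. In the first case we call $\ell$ {\em real}. Its real zeros then form a curve, and $\kappa(\ell)$ is a real field with $\vcd\kappa(\ell)=1$. In the second case the origin is an isolated real zero of $\ell$.

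\begin{lem} \label{approx}
Let $G\subseteq GL_m$ be simple and simply connected over $k$. Let $\Lambda$ be a finite set of real primes, and let $g_\ell\in G(k_\ell)$ for $\ell\in\Lambda$.
\begin{enumerate}
\item There is a $g\in G(k)$ which is arbitrarily close to all the $g_\ell$.
\item If each $g_\ell$ lies in $G(k_\ell)^+$, then we may also require that $g\in GL_m(O_\ell)$ for all real primes $\ell\notin\Lambda$.
\end{enumerate}
\end{lem}

\begin{pf}
In each part, the families which can be approximated form a closed subgroup of $\prod_\Lambda G(k_\ell)$. So we may fix $\ell\in\Lambda$ and assume that the other components are 1. We also note that if $T'$ is a maximal torus of $G$ over $k_\ell$, then $uT'u^{-1}$ is defined over $k$ for some $u\in G(k_\ell)$ arbitrarily close to 1. (Approximate a regular element of $\Lie T'$ by an element of $\Lie G$ which is defined over $k$.)

(1) Let $N\subseteq G(k_\ell)$ be the closed subgroup of elements which can be approximated. Every torus $T$ has a resolution $1\to T_1\to T_0\to T\to1$ with $T_0$ quasi-trivial and $T_1$ flasque. Over any extension field $L$, the image of $T_0(L)$ is the group $RT(L)$ of $R$-trivial elements \cite{CS}. As $T_0$ satisfies weak approximation, the preceding paragraph shows that $N$ contains $RT(k_\ell)$ for every maximal $k_\ell$-torus $T$ of $G$, and hence for every $k_\ell$-torus of $G$.

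Let $n$ be the order of the automorphism group of the root system. For a maximal torus $T$, the $n$th powers in $T(k_\ell)$ are norms from the splitting field, so they lie in $RT(k_\ell)$. The regular semisimple elements are dense, so $N$ contains all $n$th powers in $G(k_\ell)$.

By \ref{bt}(c) it is enough to show that $N$ contains each $\cG_c(O_\ell)$. The kernel of $\cG_c(O_\ell)\to H_c(\kappa(\ell))$ is pro-unipotent, hence divisible, so it lies in $N$. The group $H_c(\kappa(\ell))$ is generated by the points of its tori, because each element is a product of two regular semisimple ones. Such a torus $T$ lifts to an $O_\ell$-torus in $\cG_c$, and its resolution lifts with it. A flasque torus has trivial $H^1$ over a real-closed field, so $H^1(\kappa(\ell),T_1)=1$ by \ref{sch}. Therefore every element of $T(\kappa(\ell))$ comes from $T_0(\kappa(\ell))$, and so lifts to an element of $N\cap\cG_c(O_\ell)$.

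(2) We may assume that $G$ is isotropic over $k_\ell$. Consider the elements $\lambda(c^2)$, for $\lambda$ a $k_\ell$-cocharacter of $G$ and $c\in k_\ell^*$. They generate a noncentral normal subgroup of $G(k_\ell)$, which contains $G(k_\ell)^+$ by \cite{Ti}. So it is enough to approximate one such element, and we may assume that $\lambda$ takes values in a maximal $k$-torus $T$.

Then $\lambda$ is defined over a finite extension $k'$ of $k$ which has a prime $\ell'$ with completion $k_\ell$. It induces a $k$-homomorphism $N_{k'/k}\circ\lambda$ from $R_{k'/k}\mathbb{G}_m$ to $G$, which is integral at all but finitely many primes. We add the real ones among these primes to $\Lambda$, with component 1. It now suffices to find an $f\in k'^*$ which is close to $c^2$ at $\ell'$, close to 1 at the other primes above $\Lambda$, and a unit above all real primes outside $\Lambda$.

Choose $\phi,\psi\in k'^*$, integral over $\cO$, such that $\phi/\psi$ is close to $c$ at $\ell'$ and to 1 at the other primes above $\Lambda$. Multiplying both by a general integral element, we arrange that $k'=k(\phi^2)=k(\psi^2)$. Let $w$ be the product of the primes in $\Lambda$, and set
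\[
f:=\frac{\phi^2+\epsilon w^{2r}}{\psi^2+\epsilon w^{2r}}
\]
for a large integer $r$ and a real number $\epsilon>0$. This has the required behavior above $\Lambda$.

Suppose that the numerator vanishes at a prime $\mathfrak q$ above a real prime $q\notin\Lambda$. Then $-1$ is a square in $\kappa(\mathfrak q)$, so $[\kappa(\mathfrak q):\kappa(q)]\ge2$. Hence $-\epsilon$ is a multiple root modulo $q$ of the characteristic polynomial of $\phi^2/w^{2r}$. That polynomial has nonzero discriminant, so this happens for only finitely many pairs $(q,\epsilon)$. The same holds for the denominator. Any other value of $\epsilon$ gives the required $f$.
\end{pf}

\begin{prop} \label{germ}
Let $0\ne\varpi\in\cO$. Let $\cG\subseteq GL_m$ be a simple simply connected group scheme over $\cO[1/\varpi]$, and let $\cE$ be a $\cG$-torsor with $\cE(k)\ne\emptyset$. Suppose that a point of $\cE(k_\ell)$ is given for each real prime $\ell$ dividing $\varpi$. Then there is a $\tau\in\cE(k)$ which is arbitrarily close to these points and is integral at all other real primes.
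\end{prop}

\begin{pf}
By \ref{approx}(1), some $\tau'\in\cE(k)$ is close to the given points. It fails to be integral at only finitely many other real primes $\ell$. At such a prime $\cE(O_\ell)\ne\emptyset$, because a generically trivial torsor under a reductive group over a complete discrete valuation ring is trivial \cite{Ni}. By the last sentence of \ref{bt}, we have $\tau'g_\ell\in\cE(O_\ell)$ for some $g_\ell\in\cG(k_\ell)^+$. Put $g_\ell:=1$ for the real primes dividing $\varpi$, take $g$ as in \ref{approx}(2), and set $\tau:=\tau'g$.
\end{pf}

\section{A construction} \label{constsec}

\subsection*{Two lemmas from topology}
Let $S$ be a model of $F$. We regard $S(\R)$ as a compact real algebraic subset of an affine space. For a finite set $\Sigma\subseteq S(\R)$, we write $\rho_p$ for the squared distance to $p$ and $\rho:=\prod_{p\in\Sigma}\rho_p$.

\begin{defn}
A continuous function $S(\R)\setminus\Sigma\to\C$ is {\em admissible} if near each $p\in\Sigma$ it is a quotient $\phi/\psi$ of real-analytic functions, where $\psi$ is real-valued and has no zero other than possibly $p$.
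\end{defn}

By {\L}ojasiewicz's inequality, such a $|\psi|$ is bounded below near $p$ by a power of $\rho_p$. So an admissible function is $O(\rho^{-e})$ for some $e$.

\begin{lem} \label{sw}
Let $g$ be admissible, $r\ge0$ an integer, and $\epsilon>0$. There is a $u\in K$, regular on $S(\R)\setminus\Sigma$, such that $|g-u|\le\epsilon\rho^r$.
\end{lem}

\begin{pf}
For $p\in\Sigma$, write $g=\phi/\psi$ as above. Choose polynomials $\phi_p$ and $\psi_p$ which agree with $\phi$ and $\psi$ to high order at $p$, with $\psi_p$ real and with $\phi_p$ vanishing to high order at the other points of $\Sigma$. Set $u_p:=\phi_p\psi_p/(\psi_p^2+\rho_p^j)$, which is regular away from $p$. If $j$ and the orders of contact are large, then $g-u_p=o(\rho^r)$ at $p$, and $u_p=o(\rho^r)$ at the other points of $\Sigma$. So $(g-\sum u_p)/\rho^r$ extends continuously to $S(\R)$, and we approximate it by a polynomial using the Stone--Weierstrass theorem.
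\end{pf}

The next lemma removes the only topological obstruction that we will meet.

\begin{lem} \label{loop}
Let $H$ be a semisimple simply connected $\R$-group. Every class in $\pi_1(H(\R))$ is obtained by restricting an element of $H(\R[x,y,(x^2+y^2)^{-1}])$ to a circle around the origin.
\end{lem}

\begin{pf}
The classes so obtained form a subgroup. For $H=SL_2$ the matrix
\[
\begin{pmatrix} x&-y/(x^2+y^2)\\ y& x/(x^2+y^2)\end{pmatrix}
\]
gives a generator. So it suffices to recall why $\pi_1(H(\R))$ is generated by loops coming from homomorphisms $SL_2\to H$.

Let $\theta$ be a Cartan involution, and let $T$ be a maximal torus of $H$ containing a maximal torus of the compact group $H(\R)^\theta$. Then $\pi_1(H(\R))$ is generated by the $\theta$-fixed cocharacters of $T$. There is a $\theta$-stable system of simple roots, so these cocharacters are generated by the sums of the $\theta$-orbits of simple coroots. If an orbit consists of two orthogonal coroots, the loop comes from $SL_2(\C)$ and is contractible. Otherwise the sum is the coroot of a $\theta$-fixed root, and the loop comes from $SU(2)$ or from $SL_2(\R)$.
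\end{pf}

\subsection*{The construction}
Suppose that $K\ne F$, and write $\iota$ for the nontrivial $F$-automorphism of $K$.

\begin{const} \label{reduce}
Let $G$ be simple and simply connected over $F$. Let $Q$ be a parabolic subgroup of $G_K$ which is opposite to $\iota(Q)$, and let $M\subseteq G$ be the $F$-subgroup with $M_K=Q\cap\iota(Q)$. Then every locally trivial $G$-torsor $E$ is induced from an $M$-torsor which is locally trivial and is trivial over $K$.
\end{const}

\begin{pf}
By \ref{cplx} we may identify $E_K$ with $G_K$. The variety $E/M$ is open in $R_{K/F}(E_K/Q)$. For $v\in(E/M)(F)$, the fiber $E_v$ of $E\to E/M$ is an $M$-torsor which induces $E$. It is trivial over $K$, because $G(K)\to(G_K/Q)(K)$ is surjective and $H^1(K,M)\to H^1(K,Q)$ is injective. We must find a $v$ for which $E_v$ is locally trivial. If $F$ has no orderings, any point of the rational variety $E/M$ will do, so we assume that $F$ is real.

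Let $\Aff^n\subseteq E_K/Q$ be the big cell. Its preimage in $E_K$ is defined by $a\ne0$ for some $a\in K[E]$. Let $E^\circ\subseteq E$ be defined by $a\,\iota(a)\ne0$. We have a smooth morphism $f\colon E^\circ\to R_{K/F}\Aff^n$.

Take $S$ as in Proposition \ref{model}. Over a small enough affine open set $U\subseteq S$, the data above extend to a simple group scheme $\cG\subseteq GL_m$, a torsor $\cE$, a function $a$, and a smooth map $f$ on $\cE^\circ$. We may also assume that the zero set of $a$ in $\cE(\R)$ has codimension at least 2, since in each fiber it is the preimage of a complex hypersurface under a submersion.

Near each point of $U(\R)$, both $\cG$ and $\cE$ are analytically constant. The fibers $\cE_s(\R)$ are nonempty, since otherwise Tarski's principle would give an ordering $P$ with $E(F_P)=\emptyset$. They are connected, because $G$ is simply connected.

Let $D$ be the curve $S\setminus U$. Choose a $\varpi\in F$ which is regular and nonnegative on $S(\R)$, and which near each real point is a unit times the square of a local equation of $D$. (For a sufficiently ample divisor $D'$, divide the sum of the squares of a basis of $H^0(S,\cO(D'-D))$ by the corresponding sum for $H^0(S,\cO(D'))$.)

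\smallskip
{\em Step 1: the required precision.} Let $b_1,\ldots,b_t$ generate the $\R$-algebra of regular functions on $\cE^\circ$, and put $\|e\|:=1+\sum|b_j(e)|$. The image of $\cE^\circ(\R)$ in $U(\R)\times\C^n$ is open and semialgebraic. Since $\|\cdot\|$ is proper, there are a constant $c>0$ and an integer $\nu\ge0$ such that for $s\in U(\R)$, $e\in\cE_s^\circ(\R)$, and $w\in\C^n$,
\begin{equation} \label{margin}
|w-f(e)|\le c\,\|e\|^{-\nu}\quad\Longrightarrow\quad w\in f(\cE_s^\circ(\R)).
\end{equation}

Let $D_i$ run over the components of $D$ which have infinitely many real points. By Lemma \ref{dvf}, $E$ has a point over the completion of $F$ at $D_i$. As $E$ is smooth, $E^\circ$ has a point $\tau_i$ over the henselization. Near all but finitely many points of $D_i(\R)$, this is an analytic section of $\cE^\circ(\R)$ off $D_i$, meromorphic along $D_i$.

Choose $d\ge0$ such that each $\varpi^db_j(\tau_i)$ is integral at $D_i$, and put $N:=\nu d$. Choose $h\in K^n$ such that each $(f(\tau_i)-h)/\varpi^N$ is integral at $D_i$. We may assume that $h$ is regular on $U(\R)$. Indeed, write $h=\phi/\psi$ with $\phi$ and $\psi$ regular on $S(\R)$ and $\psi\in F$, and replace it by $\phi\psi/(\psi^2+\varpi^r)$ for large $r$.

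For a section $\tau$ of $\cE^\circ$, we call
\begin{equation} \label{test}
\varpi^db_j(\tau)\quad\text{and the components of}\quad(f(\tau)-h)/\varpi^N
\end{equation}
its {\em test functions}. Our aim is a section over $U(\R)$ minus a finite set whose test functions extend to admissible functions.

Fix a finite set $\Sigma_0\subseteq D(\R)$ containing the real singular points of $D$, such that near each point of $D_i(\R)\setminus\Sigma_0$ the section $\tau_i$ is defined and its test functions are analytic. The coordinates of $\tau_i$ and the function $1/a(\tau_i)$ have poles of bounded order along $D_i$. So there is an integer $N'>0$ with the following property.
\begin{quote}
$(*)$ Suppose that $g$ is a section of $\cG(\R)$ with $g-1=O(\varpi^{N'})$ near a point of $D_i(\R)\setminus\Sigma_0$. Then $\tau_ig$ lies in $\cE^\circ$ near that point, and its test functions differ from those of $\tau_i$ by $O(\varpi)$. The same holds, in terms of valuations, in the completion at any analytic branch of $D_i$.
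\end{quote}

\smallskip
{\em Step 2: a section near $D(\R)$.} Let $p\in\Sigma_0$. Each real prime of the analytic local ring at $p$ which divides $\varpi$ is a branch of some $D_i$. Apply Proposition \ref{germ} to the points $\tau_i$, as we may by the choice of $S$. We get a meromorphic germ $\tau_p$ which is close to $\tau_i$ at these branches and is integral at all other real primes. In particular it is an analytic section of $\cE(\R)$ off $D(\R)$ in a small disc around $p$.

If the approximation is close enough, then $g:=\tau_i^{-1}\tau_p$ satisfies $g-1=O(\varpi^{N'})$ near each point of $D_i(\R)\setminus\{p\}$ in a small enough disc. (To see this, compare the coordinates of both sections with elements of $F$ which approximate those of $\tau_i$.) Near these points $\log g$ lies in $\Lie\cG$, because the eigenvalues of $g$ are close to 1. Let $\chi$ be a smooth function with values in $[0,1]$, supported in the disc and equal to 1 near $p$. Then $\tau_i\exp(\chi\log g)$ interpolates between $\tau_p$ and $\tau_i$, and $(*)$ applies to it.

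Doing this for all $p\in\Sigma_0$, we obtain a neighborhood $W$ of $D(\R)$ and a smooth section $\tau$ of $\cE(\R)$ over $W\setminus D(\R)$. It equals $\tau_p$ near each $p\in\Sigma_0$, and it has the form $\tau_ig$ described in $(*)$ near the other points of $D(\R)$.

\smallskip
{\em Step 3: extension.} Choose a small regular value $\delta>0$ of $\varpi$ such that $\{\varpi\le\delta\}\subseteq W$, and triangulate the compact surface $\{\varpi\ge\delta\}$. The fibers of $\cE(\R)$ are connected, so $\tau$ extends over the 1-skeleton. On the boundary of a triangle with barycenter $q$, it defines a class in $\pi_1(\cG_q(\R))$. By Lemma \ref{loop}, the same class is defined by a meromorphic germ of a section at $q$ whose denominators are powers of $x^2+y^2$ in local coordinates. We join this germ to the boundary by a homotopy.

After smoothing, we have a smooth section $\tau$ of $\cE(\R)$ over $U(\R)\setminus\Sigma_1$, where $\Sigma_1$ is the union of $\Sigma_0$ and the set of barycenters. At each point of $\Sigma_1$ it is meromorphic, and integral at the real primes which do not divide $\varpi$.

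\smallskip
{\em Step 4: general position.} Let $X_1,\ldots,X_l$ generate $\Lie\cG$ over $U$, and choose $r$ such that the matrices $\varpi^{r-N'}X_j$ are regular on $S(\R)$. For $\eta$ in a small ball around $0\in\R^l$, the section
\[
\tau_\eta:=\tau\exp\Big(\varpi^r\sum\eta_jX_j\Big)
\]
still satisfies the congruences of Step 2 and has the properties listed at the end of Step 3. The map $(s,\eta)\mapsto\tau_\eta(s)$ is a submersion. By Sard's theorem we may replace $\tau$ by a $\tau_\eta$ which is transverse to a stratification of $\{a=0\}$.

The zeros of $a(\tau)$ in $U(\R)\setminus\Sigma_1$ are then isolated. They do not accumulate on $D(\R)\setminus\Sigma_0$, by $(*)$. They do not accumulate at a point of $\Sigma_1$, since near such a point they form a semianalytic set. So there are finitely many of them. A $C^1$-small change near each one makes $\tau$ analytic there and keeps a single transverse zero. Let $\Sigma$ be the union of $\Sigma_1$ and the set of these zeros.

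The test functions of $\tau$ extend continuously to $S(\R)\setminus\Sigma$, by $(*)$. At a point of $\Sigma$ they are meromorphic germs. These have no pole at the real primes dividing $\varpi$, again by $(*)$. They have no pole at the other real primes, since there $\tau$ and $h$ are integral and $|a(\tau)|^2$ is a unit. So their denominators have isolated real zeros, and the test functions are admissible.

\smallskip
{\em Step 5: approximation.} By the first part of (\ref{test}), we have $\|\tau\|\le C\varpi^{-d}\rho^{-e}$ for some constant $C$ and integer $e$. Apply Lemma \ref{sw} to the second part of (\ref{test}). We get a $u\in K^n$ such that $v:=h+\varpi^Nu$ satisfies
\[
|v-f(\tau)|\le c\,C^{-\nu}\varpi^{\nu d}\rho^{\nu e}\le c\,\|\tau\|^{-\nu}
\]
on $U(\R)\setminus\Sigma$. By (\ref{margin}), $v(s)$ lies in $f(\cE_s^\circ(\R))$ for all $s\in U(\R)\setminus\Sigma$. By Tarski's principle, $v$ lies in $f(E^\circ(F_P))$ for every ordering $P$ of $F$. In particular $v\in(E/M)(F)$, and $E_v$ is locally trivial.
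\end{pf}

\section{The Hasse principle} \label{mainsec}

\begin{thm} \label{main}
Let $F$ be a finitely generated extension of $\R$ of transcendence degree $2$, and let $G$ be a semisimple simply connected $F$-group. If $G$ has factors of trialitarian type $D_4$, suppose that they become quasi-split over $F(\sqrt{-1})$. Then the map
\[
H^1(F,G)\longrightarrow\prod_PH^1(F_P,G)
\]
is injective. In particular this holds for every simply connected group of type $E_6$, $E_7$, or $E_8$.
\end{thm}

\begin{pf}
By \ref{cplx}, twisting $G$ by a cocycle with values in $G$ does not change $G_K$. So it is enough to show that every locally trivial $G$-torsor $E$ is trivial. By Shapiro's lemma we may assume that $G$ is simple, after replacing $F$ by a finite extension. By \ref{cplx} and \ref{bp} we may assume that $K\ne F$, and that $G$ is of type $E_n$ or is trialitarian.

Suppose first that $G$ is of type $E_n$. Let $\alpha$ be the simple root in the following table. The last column is what remains of the extended Dynkin diagram when $\alpha$ is deleted.
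\[
\begin{array}{c|cc}
G&\alpha&H\\ \hline
E_6&\alpha_4&A_2\times A_2\times A_2\\
E_7&\alpha_3&A_2\times A_5\\
E_8&\alpha_2&A_8
\end{array}
\]
In each case $\alpha$ is fixed by the automorphisms of the Dynkin diagram, it has coefficient 3 in the highest root, and $\omega_\alpha$ lies in the root lattice. Let $X$ be the $F$-variety of maximal parabolic subgroups attached to $\alpha$. By \ref{cplx} it has a $K$-point, so $R_{K/F}X_K$ is rational and its $F$-points are dense. A general $Q\in X(K)$ is therefore opposite to $\iota(Q)$. Let $M$ be as in \ref{reduce}.

Over an algebraic closure, the one-dimensional central torus of $M$ grades $\Lie G$ by the coefficient of $\alpha$. The Galois group preserves this grading up to sign. So the parts of degree $0$ and $\pm3$ make up the Lie algebra of a semisimple $F$-subgroup $H\supseteq M$, whose type is shown in the table. The coroot lattice of $H$ has index 3 in that of $G$. Hence the kernel $\mu$ of the simply connected cover $\widetilde H\to H$ has order 3.

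By Construction \ref{reduce}, $E$ comes from a class $\zeta\in H^1(F,H)$ which is locally trivial and is trivial over $K$. The image of $\zeta$ in $H^2(F,\mu)$ is killed by 3 and by $[K:F]=2$, so $\zeta$ lifts to a class $\widetilde\zeta\in H^1(F,\widetilde H)$. Over $F_P$ this class comes from $H^1(F_P,\mu)$, which is trivial. Thus $\widetilde\zeta$ is locally trivial. The group $\widetilde H$ is classical, so $\widetilde\zeta$ is trivial by \ref{bp}, and so is $E$.

Now suppose that $G$ is trialitarian and that $G_K$ is quasi-split. We take for $Q$ a general Borel subgroup of $G_K$, so that $M$ is a maximal torus. The Galois group permutes the simple coroots up to sign. So $M=M_1\times M_2$ over $F$, where $M_1$ corresponds to the central vertex of the Dynkin diagram and $M_2$ to the other three. These tori lie in simply connected $F$-subgroups of types $A_1$ and $A_1\times A_1\times A_1$, which are normalized by $M$.

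By Construction \ref{reduce}, $E$ comes from a class $(\zeta_1,\zeta_2)\in H^1(F,M)$ with both components locally trivial. By \ref{bp}, $\zeta_1$ has trivial image in $H^1(F,G)$. Twisting by $\zeta_1$ does not change $M$, and by \ref{bp} again, $\zeta_2$ has trivial image in the cohomology of the twisted group. So $(\zeta_1,\zeta_2)$ and $(\zeta_1,1)$ have the same image in $H^1(F,G)$, and $E$ is trivial.
\end{pf}

\begin{rmk} \label{rest}
If $G$ is trialitarian and $G_K$ is not quasi-split, then Construction \ref{reduce} still applies to the parabolic subgroup attached to the central vertex. But that root has coefficient 2 in the highest root. The group $\mu$ then has order 2, and our argument does not show that the class in $H^2(F,\mu)$ vanishes. This is the only case of the conjecture over $F$ which we leave open.
\end{rmk}

\section{Gifts over real surfaces} \label{giftsec}

Recall from \cite[\S3]{G} that a gift $\gift=(A,\sigma,\pi)$ consists of a central simple algebra $A$ of degree 56, a symplectic involution $\sigma$, and a linear map $\pi\colon A\to A$, subject to five axioms. The functor $\gift\mapsto\Aut(\gift)$ is an equivalence between gifts and adjoint groups of type $E_7$. The simply connected cover $\Iso(\gift)$ is a subgroup of $\mathrm{Sp}(A,\sigma)$, and both groups have center $\mu_2$.

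Over a real-closed field $R$ there are four gifts, and we need the following facts about them from \cite[\S6]{G}. For the two with $A$ split, the map $H^1(R,\mu_2)\to H^1(R,\Iso(\gift))$ is trivial. For the other two, $\sigma$ is adjoint to a quaternionic hermitian form of signature $\pm4$ or $\pm28$ respectively, so the class of $-1$ remains nontrivial in $H^1(R,\mathrm{Sp}(A,\sigma))$. The four gifts are distinguished by the signatures $7$, $-25$, $-5$, and $-133$ of their Killing forms.

\begin{thm} \label{gifts}
Two gifts $\gift=(A,\sigma,\pi)$ and $\gift'=(A',\sigma',\pi')$ over $F$ are isomorphic if and only if $(A,\sigma)\cong(A',\sigma')$ and the Killing forms of $\Aut(\gift)$ and $\Aut(\gift')$ have the same signature at every ordering of $F$.
\end{thm}

\begin{pf}
The conditions are clearly necessary. Suppose that they hold. The class of $\gift'$ in $H^1(F,\Aut(\gift))$ is then locally trivial, and it has trivial image in $H^1(F,\Aut(A,\sigma))$. So its image in $H^2(F,\mu_2)$ is trivial, and it lifts to a class $\xi\in H^1(F,\Iso(\gift))$. The image of $\xi$ in $H^1(F,\mathrm{Sp}(A,\sigma))$ comes from $H^1(F,\mu_2)$. Changing the lift, we may assume that this image is trivial.

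Over each $F_P$, the class $\xi$ comes from an element of $H^1(F_P,\mu_2)$. If $A$ splits over $F_P$, every such element has trivial image in $H^1(F_P,\Iso(\gift))$. If not, the element itself is trivial, because it dies in $H^1(F_P,\mathrm{Sp}(A,\sigma))$. So $\xi$ is locally trivial, and it is trivial by Theorem \ref{main}.
\end{pf}

Over a number field, a group of type $E_7$ is determined up to isogeny by $A$ and its real forms. Over a real surface the involution is really needed.

\begin{eg}
Let $F=\R(x,y)$. Let $C$ be the Cayley algebra with norm $n_C=\langle1,1\rangle\otimes\langle1,-x\rangle\otimes\langle1,-y\rangle$. Let $J$ be the split Albert algebra, and let $J':=\mathfrak H_3(C,\langle1,-1,1\rangle)$. Both are split by $K$. Applying the construction of \cite[\S5]{G} to these algebras and the quaternion algebra $(-1,-1)_F$, we get two gifts with the same algebra $M_{28}((-1,-1)_F)$. Their involutions are adjoint to the hermitian forms
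\[
4\langle1\rangle\perp12\langle1,-1\rangle\quad\text{and}\quad4\langle1\rangle\perp\langle1,-1,-1\rangle\otimes n_C.
\]
The first has signature 4 at every ordering. The second has signature $-4$ where $x$ and $y$ are both negative, and signature 4 elsewhere. So the two gifts are isomorphic over every real closure of $F$.

If the involutions were isomorphic, the hermitian forms would be similar, and the similarity factor would be negative exactly where $x$ and $y$ are both negative. But every nonzero element of $\R((x))((y))$ is negative at an even number of the four orderings of that field. So the two gifts are not isomorphic.
\end{eg}

\end{document}
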